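# Exponential growth of colored HOMFLY homology for all knots, and a triply graded formula for torus knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** Conners proved that the colored HOMFLY homology of a positive torus knot grows exactly exponentially in the color once the quantum grading is forgotten. We prove this for every knot, for the Poincaré series normalized by the unknot, and refine it to a congruence in the quantum variable. For reduced homology, exact growth is equivalent to a freeness property, which fails for $9_{42}$. For all torus knots and a family of their cables we prove freeness and restore the quantum grading: the $k$-colored Poincaré polynomial is an explicit $q$-deformed $k$-th power of the uncolored one.

## 1. Introduction

Let $K$ be a knot, presented as the closure of a braid $\beta$. Let $H_k(K)$ be its unreduced HOMFLY homology colored by $\wedge^k$ [MSV, WW17]. It is a module over the ring $\Lambda_k$ of symmetric polynomials in $k$ variables. Let $\overline H_k(K)$ be the reduced homology [Wed, Con25].

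We record the Hochschild, polynomial and homological degrees by $a,Q,t$, and put $A=aQ^{-1}$, $T=t^2Q^{-1}$. Define
$$P_k=\frac{\dim H_k(K)}{\dim H_k(\bigcirc)},\qquad \overline P_k=\dim \overline H_k(K).$$
Both are Laurent polynomials, and $P_1=\overline P_1$. We compute all colors from the same braid, with the normalization of §2. The symbol $\doteq$ means equality up to a monomial.

### Previous results

Gorsky, Gukov and Stošić [GGS] conjectured exact exponential growth for certain knots, including torus knots. The best results I know are these.

* Wedrich [Wed] proved the lower bound $\overline P_k(1,1,1)\ge \overline P_1(1,1,1)^k$ for all knots.
* Conners [Con25] proved $P_k|_{Q=1}\doteq(P_1|_{Q=1})^k$ for positive torus knots. He states this for $\overline P_k$, using his Theorem 1.1, which asserts that $P_k=\overline P_k$ always.
* Xu [Xu] found a closed formula retaining $Q$, for the $A=0$ part of $T(2,2n+1)$.

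For Euler characteristics, the identity at $Q=1$ is known for all knots (see [Zhu]), and factorization at roots of unity was observed in [KM]. Formulas of the shape (1.1) below are predicted by the knots–quivers correspondence [KRSS]. At the polynomial level they were found there for two-strand and some three-strand torus knots, and proved for arborescent knots in [SW].

### New results

Regard $\Lambda_k$ as the coordinate ring of monic polynomials of degree $k$. Put
$$S_{k,l}=(\Lambda_k\otimes\Lambda_l)[\mathrm{Res}^{-1}],$$
where Res is the resultant. Multiplication of polynomials makes this a $\Lambda_{k+l}$-algebra.

**Theorem A.** *For every knot $K$ and all $k,l\ge1$ there is an isomorphism of triply graded $S_{k,l}$-modules*
$$H_{k+l}(K)\otimes_{\Lambda_{k+l}}S_{k,l}\;\cong\;\big(H_k(K)\otimes H_l(K)\big)[\mathrm{Res}^{-1}].$$
*Consequently $P_{k+l}\equiv P_kP_l \pmod{Q^k-1}$. In particular, for every knot,*
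$$P_k|_{Q=1}=\big(P_1|_{Q=1}\big)^k .$$

**Theorem B.** *For every knot, $\overline P_k|_{Q=1}=(\overline P_1|_{Q=1})^k+(1+t)E_k(a,t)$, where $E_k$ has nonnegative coefficients. The following are equivalent:*

1. *$E_k=0$;*
2. *$H_k(K)$ is free over $\Lambda_k$;*
3. *$P_k=\overline P_k$.*

*These conditions fail for $K=9_{42}$ and $k=2$.*

Failure of exact growth for $9_{42}$ was predicted in [GS]. It shows that [Con25, Theorem 1.1] is false in general. The proof there identifies chain groups degree by degree without checking compatibility with the differential. We do not use that theorem. Our next result proves it for torus knots, so the torus knot results of [Con25, Xu] stand.

In §5 we recall the *Hogancamp–Mellit knots*. By [CGHM, Theorem 3] they are the Coxeter knots of triangular partitions. They include every positive torus knot $T(p,p')$ and its $(d,dpp'+1)$-cables.

**Theorem C.** *Let $K$ be a Hogancamp–Mellit knot. Then $H_k(K)$ is free over $\Lambda_k$ for all $k$. Put $\xi=Q^{-1}$. There are explicit monomials $\mathsf m_\pi$, indexed by an ordered set $\Pi$, and an explicit symmetric matrix $(C_{\pi\pi'})$ of nonnegative integers, such that $\overline P_1\doteq\sum_\pi\mathsf m_\pi$ and, for all $k$,*
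$$\overline P_k\doteq\sum_{\substack{\mathbf d\in\mathbb N^\Pi\\|\mathbf d|=k}}\begin{bmatrix}k\\ \mathbf d\end{bmatrix}_\xi\;\xi^{\,\sum_\pi C_{\pi\pi}\binom{d_\pi}{2}+\sum_{\pi<\pi'}C_{\pi\pi'}d_\pi d_{\pi'}}\prod_\pi \mathsf m_\pi^{d_\pi}.\tag{1.1}$$
*The same holds for the mirror image (the closure of $\beta^{-1}$), with all variables inverted. In particular, the result covers all torus knots.*

The bracket is the Gaussian multinomial coefficient. At $Q=1$, formula (1.1) becomes the multinomial theorem and recovers Conners's growth theorem. In general it is the column-colored form of the refined knots–quivers correspondence, with one node for each generator of $\overline H_1(K)$. We do not construct the fourth grading conjectured in [GGS].

## 2. Conventions and standard facts

We work over $\mathbb C$. A polynomial in $a,Q,t$ in front of a module denotes a direct sum of shifts.

**Webs.** Label each edge of color $c$ in an upward web by a generic monic polynomial in $u$ of degree $c$. At each vertex, require the product of the incoming labels to equal the product of the outgoing labels. The resulting graded ring, with no shift, is the singular Soergel bimodule of the web. The product $F$ of the labels across a horizontal slice is independent of the slice. Hence $\Lambda_N$ acts centrally, where $N$ is the total color.

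**Crossings.** Consider a positive crossing with bottom labels $f_1,f_2$ of degrees $c_1,c_2$ and top labels $g_1,g_2$ of degrees $c_2,c_1$. For $0\le j\le\min(c_1,c_2)$, the ladder $W_j$ has further labels $b,r,s$ with
$$\deg b=j,\qquad f_2=br,\qquad g_2=bs,\qquad f_1r=g_1s.$$
The Rickard complex is $\bigoplus_j t^jQ^{\binom j2}W_j$. Its usual differential [HRW1] is a substitution followed by a Demazure operator:
$$(d\varphi)(b,r,s)=\sum_{b(z)=0}\frac{\varphi\big(b/(u-z),\,(u-z)r,\,(u-z)s\big)}{(\partial_u b)(z)}.\tag{2.1}$$
The ladder is free over the coefficient ring of $b$, so identities involving (2.1) may be checked where $b$ has distinct roots. A negative crossing is assigned the homotopy inverse complex.

Write $[\![D]\!]$ for the complex of a diagram $D$. Write $H(D)$ for the cohomology obtained after applying Hochschild cohomology $HH$ termwise. Thus $H_k(K)=H(\beta_k)$, where $\beta_k$ is $\beta$ colored by $k$. Let $\sigma_i$ be an uncolored positive crossing. Let $B_l$ be the web that merges $l$ uncolored strands and splits them again.

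We use the following known facts.

**(F1)** The complexes satisfy the braid relations, and a strand slides over or under a vertex, up to homotopy and shift. Also $\sigma_iB_l\simeq B_l\sigma_i\simeq QB_l$ for $i<l$ [WW17, HRW1].

There is no shift when the sliding strand has color 1. Indeed, the cohomology of a positive crossing of colors $1$ and $c$ is free of rank one, generated in degree $t^0Q^c$, and $c$ is additive at vertices.

**(F2)** The actions of $\Lambda_c$ at the two ends of a strand through a crossing are homotopic [HRW2].

**(F3)** There is a natural isomorphism $HH(XY)\cong HH(YX)$, up to shift. If $X,Y$ are diagrams on the first $N-1$ of $N$ uncolored strands, then $H(X\sigma_{N-1}Y)\cong tH(XY)$, linearly over $\mathbb C[x_1,\dots,x_{N-1}]$. The same Markov move holds on the left [Kho, Hog].

**(F4)** For a web $W$ with equal top and bottom colors, $HH(W)$ is free over its boundary ring. For ordinary Soergel bimodules see [Ras, WW08]. The general case follows by splitting the boundary edges into uncolored ones, which by (F3) replaces $HH(W)$ by a sum of shifted copies.

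**(F5)** $H_1(K)$ is free over $\Lambda_1$, and $P_1=\overline P_1$ [Ras].

**Reduced homology.** Let $\beta$ have $n$ strands and put $R=\Lambda_k^{\otimes n}$. By (F2), all $n$ factors act in the same way on $H_k(K)$. So $H_k(K)$ is finitely generated over $\Lambda_k$.

The functor $HH$ is Koszul cohomology for the differences between top and bottom coefficients. Let $X_k$ be the complex obtained from $[\![\beta_k]\!]$ by using only the differences at positions $2,\dots,n$. Row operations over $R\otimes R$ replace the remaining $k$ differences by those of the first $k$ coefficients of $F$, which act by zero. Therefore
$$HH([\![\beta_k]\!])\cong U_kX_k,\qquad U_k=\prod_{i=1}^k(1+aQ^{-i}).$$
Since $H_k(\bigcirc)=U_k\Lambda_k$, we get
$$P_k=\prod_{i=1}^k(1-Q^i)\cdot\dim H^*(X_k).\tag{2.2}$$
This is a Laurent polynomial by Hilbert's syzygy theorem.

The reduced homology is $\overline H_k=H^*(X_k\otimes_{\Lambda_k}\mathbb C)$, where $\Lambda_k$ acts at the first position. In [Wed, Con25] the marked alphabet is set to zero before taking Koszul cohomology. By (F4) the order does not matter.

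## 3. Proof of Theorem A

The idea of splitting a color by separating roots comes from the work of Rose and Wedrich on deformed $\mathfrak{sl}_N$ homology [RW, Wed]. Here we realize it as a flat base change, so no spectral sequence intervenes.

**Lemma 3.1.** *Let $F=F'F''$ be monic polynomials over a commutative ring $O$, with $\mathrm{Res}(F',F'')$ invertible. Each monic divisor $f$ of $F$ factors uniquely as $f'f''$, with $f'\mid F'$ and $f''\mid F''$ monic of locally constant degree. If $fg\mid F$, then $(fg)'=f'g'$.*

*Proof.* We have $O[u]/(f)=O[u]/(f,F')\times O[u]/(f,F'')$, and both factors are projective over $O$. Let $f',f''$ be the characteristic polynomials of $u$ on them. Then $f=f'f''$. Cayley–Hamilton and a comparison of ranks give $(f,F')=(f')$, and likewise for $f''$.

Any factorization as in the statement satisfies $(f,F')=(f')$, which gives uniqueness. Multiplicativity follows from the exact sequence $0\to O[u]/(g)\to O[u]/(fg)\to O[u]/(f)\to0$. ∎

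**Lemma 3.2.** *Let $Z\to R$ and $Z\to S$ be maps of finitely generated commutative algebras, with $Z\to S$ étale. Let $M$ be an $R$-bimodule on which $Z$ acts centrally. Write a subscript $S$ for $\otimes_ZS$. Then naturally $HH(R,M)_S\cong HH(R_S,M_S)$.*

*Proof.* By flatness,
$$HH(R,M)_S=\mathrm{Ext}_{R\otimes R}(R,M_S)=\mathrm{Ext}_{R_S\otimes R_S}(R_S\otimes_RR_S,\,M_S).$$
The diagonal idempotent of $S\otimes_ZS$ splits $R_S\otimes_RR_S$ as $R_S\times R'$. A lift of this idempotent to $S\otimes S$ acts as $1$ on $M_S$ and as $0$ on $R'$. So $R'$ contributes nothing. ∎

Put $N=n(k+l)$ and $S=S_{nk,nl}$, so that $F=F'F''$ over $S$. The map $\Lambda_N\to S$ is étale, because its Jacobian is the Sylvester matrix. We apply $\otimes_{\Lambda_N}S$, which is exact and respects composition of bimodules.

**Step 1: webs.** By Lemma 3.1, a labeling of a web over an $S$-algebra is the same as a pair of labelings with total polynomials $F'$ and $F''$. Thus
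$$W_S=\prod (W'\otimes W'')[\mathrm{Res}^{-1}].$$
The product runs over all decompositions of the coloring into two colorings of totals $nk$ and $nl$. Zero colors are allowed.

The boundary rings decompose in the same way. So $[\![D]\!]_S$ is a matrix of complexes, indexed by splittings of the top and bottom colors, and composition is matrix multiplication. For a braid, call an entry *matched* if every strand has the same splitting at both ends.

**Step 2: unmatched entries are contractible.** Fix a strand of color $c$. Let $O$ be the quotient of $\Lambda_c\otimes S$ by the condition $f\mid F$. It acts on $[\![D]\!]_S$ through either end of the strand. By (F2) the two actions agree up to homotopy on generators, hence on all of $O$.

The idempotents recording $\deg f'$ lie in $O$. If the splittings at the two ends differ in some entry, one of these idempotents acts there as $1$ through one end and as $0$ through the other. The identity of that entry is therefore null-homotopic.

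**Step 3: matched entries.** A matched entry of a positive crossing has terms $(W'_{j'}\otimes W''_{j''})[\mathrm{Res}^{-1}]$, where $b=b'b''$. Multiply this term by
$$\rho(b',b'')=\prod_{b'(z)=0,\ b''(w)=0}(z-w).$$
This element divides $\mathrm{Res}(F',F'')$, so it is a unit. If $z$ is a root of $b'$, then
$$(\partial_ub)(z)=(\partial_ub')(z)\,b''(z),\qquad \rho(b',b'')=b''(z)\,\rho\big(b'/(u-z),b''\big).$$
If $z$ is a root of $b''$, then
$$(\partial_ub)(z)=b'(z)\,(\partial_ub'')(z),\qquad \rho(b',b'')=(-1)^{j'}b'(z)\,\rho\big(b',b''/(u-z)\big).$$
So multiplication by $\rho$ turns (2.1) into $d'\otimes1+(-1)^{j'}1\otimes d''$. It preserves degrees, because $\binom{j'+j''}2=\binom{j'}2+\binom{j''}2+j'j''$.

The matched entry is thus the localized tensor product of two Rickard complexes. The same holds for negative crossings by uniqueness of inverses, and then for all braids by composition.

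**Step 4: closure.** Hochschild cohomology over a product of rings sees only diagonal entries. Since $\beta$ closes to a knot, there is exactly one matched diagonal entry: every strand splits as $k+l$. That entry is $([\![\beta_k]\!]\otimes[\![\beta_l]\!])[\mathrm{Res}^{-1}]$.

Apply Lemma 3.2 to $\Lambda_N\to S$ and to $\Lambda_{nk}\otimes\Lambda_{nl}\to S$, and use the Künneth formula. This gives
$$H_{k+l}\otimes_{\Lambda_N}S\cong(H_k\otimes H_l)[\mathrm{Res}(F',F'')^{-1}],$$
linearly over the boundary ring.

On the left, $\Lambda_N$ acts through $F=f^n$, and Lemma 3.1 identifies $\Lambda_{k+l}\otimes_{\Lambda_N}S$ with $S_{k,l}$. On the right, $\mathrm{Res}(F',F'')$ acts as $\mathrm{Res}(f',f'')^{n^2}$. This proves the isomorphism in Theorem A.

**Step 5: the congruence.** Let $\zeta^k=1$, and let $\zeta$ act in $Q$-degree $j$ by $\zeta^j$. Let $M$ be a finitely generated graded $\Lambda_c$-module and $x$ a $\zeta$-fixed point of $\operatorname{Spec}\Lambda_c$. A finite graded free resolution gives
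$$\Big(\prod_{i=1}^c(1-Q^i)\dim M\Big)\Big|_{Q=\zeta}=\sum_i(-1)^i\operatorname{tr}\big(\zeta\mid \mathrm{Tor}_i(M,\mathbb C_x)\big).$$

The point $(u^k-1,\,u^l)$ of $\operatorname{Spec}S_{k,l}$ is $\zeta$-fixed. Take these traces there on both sides of the isomorphism, in each $(a,t)$-degree. By flatness and (2.2),
$$U_{k+l}P_{k+l}=U_kP_k\cdot U_lP_l\quad\text{at }Q=\zeta.$$
At $Q=\zeta$ we also have $U_{k+l}=U_kU_l\neq0$. Hence $P_{k+l}-P_kP_l$ vanishes at every $k$-th root of unity. Taking $\zeta=1$ and inducting gives the last assertion. ∎

## 4. Proof of Theorem B

By (F4), $X_k$ is a bounded complex of free graded $\Lambda_k$-modules. Its cohomology is finitely generated. It is therefore homotopy equivalent to a finite minimal complex, which has the form $(\overline H_k\otimes\Lambda_k,\partial)$.

By (2.2), $P_k|_{Q=1}$ records the ranks of the cohomology modules of this complex. Counting ranks over the fraction field gives
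$$\overline P_k|_{Q=1}=P_k|_{Q=1}+(1+t)E_k,\qquad E_k=\sum_{i,j}a^it^j\operatorname{rank}\partial^{i,j}.$$
Theorem A and (F5) now give the stated identity.

If $E_k=0$, then $\partial=0$ and $H_k$ is free. If $H_k$ is free, then $X_k$ is homotopy equivalent to its cohomology, so $P_k=\overline P_k$. Finally, $P_k=\overline P_k$ forces $E_k=0$.

For $K=9_{42}$ we use two published computations.

* $\overline H_1(K)$ lies in three consecutive Hochschild degrees [Ras, NS].
* For a two-strand cable of $K$, the Morton–Franks–Williams bound $\frac12\operatorname{breadth}_v+1$ of the normalized HOMFLY polynomial exceeds $6$. This is how Morton and Short show that $K$ has braid index four [MS].

Suppose $E_2=0$. Then $\overline H_2$ lies in five consecutive Hochschild degrees, and $H_2$ in seven. So the unnormalized $\wedge^2$-colored polynomial has $v$-breadth at most $12$. The $S^2$-colored polynomial is obtained from it by a substitution in the quantum variable, and so involves the same powers of $v$.

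Up to a power of $v$, the unnormalized polynomial of any two-strand cable is a linear combination of these two, with coefficients independent of $v$. After division by the unknot its breadth is at most $10$. The bound is then at most $6$, a contradiction. ∎

**Lemma 4.1.** *If $H(\beta_k)$ is free over $\Lambda_k$, then so is $H(\beta_k^{-1})$. Their polynomials $\overline P_k$ agree up to a monomial after inverting all variables.*

*Proof.* The inverse of an invertible complex is its dual, so $[\![\beta_k^{-1}]\!]\simeq\mathrm{Hom}_R([\![\beta_k]\!],R)$. Self-duality of Koszul complexes and (F4) give, up to shift,
$$HH([\![\beta_k^{-1}]\!])\simeq\mathrm{Hom}_R\big(HH([\![\beta_k]\!]),R\big).$$
The ring $\Lambda_k$ is the quotient of $R$ by a regular sequence. So $\mathrm{Ext}^j_R(\Lambda_k,R)$ is nonzero for a single $j$, where it is a shift of $\Lambda_k$. The universal coefficient spectral sequence collapses, and $H(\beta_k^{-1})$ is a shift of $\mathrm{Hom}_{\Lambda_k}(H(\beta_k),\Lambda_k)$. Finally, $U_k$ is invariant under inversion up to a monomial. ∎

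## 5. Freeness for Hogancamp–Mellit knots

We use the diagrams and moves of [HM]. The resulting recursion is a form of the one in [Con23]. The new point is to keep track of the module structure.

A *state* is a pair $(v,w)$ of binary words with $l$ ones each. Let $v$ have $m$ zeros and $w$ have $n$ zeros, and put $N=m+n+l$. Form two words of length $N$:

* the bottom word $\mathsf R^mw$, reading $0$ as $\mathsf L$ and $1$ as $\mathsf M$;
* the top word $\mathsf L^nv$, reading $0$ as $\mathsf R$ and $1$ as $\mathsf M$.

The uncolored diagram $D(v,w)$ has three layers. The front layer joins the $\mathsf R$'s in order. The back layer joins the $\mathsf L$'s in order. The middle layer joins the $\mathsf M$'s through one copy of $B_l$. A crossing is positive when the strand moving right is in front. By (F1), $H(v,w):=H(D(v,w))$ does not depend on how the layers are drawn.

Let $G=G(v,w)$ be the graph on $\{1,\dots,N\}$ with an edge $i\to j$ for each $\mathsf R$- or $\mathsf L$-strand from bottom position $i$ to top position $j$. Call the state *acyclic* if $G$ has no cycles or loops. Then $G$ consists of $l$ paths, possibly single vertices. By (F2), $H(v,w)$ is a module over
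$$R_G=\mathbb C[x_1,\dots,x_N]/(x_i-x_j: i\to j),$$
a polynomial ring in $l$ variables.

A *Hogancamp–Mellit knot* is the closure of the braid $D(v,w)$ for an acyclic state with $l=1$. The state $(10^{p-1},10^{p'-1})$ gives $T(p,p')$ [HM].

The following local computations are known (compare [Con23, HRW1]). We include proofs.

**Lemma 5.1.**

*(a) Closing the last strand of $B_l$ gives $(Q^{l-1}+A)\,B_{l-1}[x_l]$ in the derived category, linearly in $x_l$.*

*(b) Let an uncolored strand start to the left of $B_l$, pass in front of it, and return behind it. Let $x,z$ be the bottom and top variables of this strand. The resulting complex is homotopy equivalent to*
$$Q^{l-1}\big[\,QB_{l+1}\xrightarrow{\,x-z\,}tB_{l+1}\longrightarrow t^2(1\boxtimes B_l)\,\big].$$

*Proof.* (a) Resolve $B_l$ by the Koszul complex on the coefficients of $\prod(u-x_i)-\prod(u-x_i')$. Set $x_l=x_l'$. Row operations turn these coefficients into the defining relations of $B_{l-1}$ and one zero of degree $l$. In cohomological grading, this contributes the factor $A(1+a^{-1}Q^l)=A+Q^{l-1}$.

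(b) By (F1), it suffices to compute the full twist on two strands of colors $1$ and $l$. Let $F$ be the total polynomial and $y$ the middle variable of the uncolored strand. Put $W=\Lambda_{l+1}[x,z]/(F(x),F(z))$. Consider the divided differences
$$f=F[x,y],\qquad g=F[z,y],\qquad e=F[x,y,z].$$
They are monic in $y$ of degrees $l,l,l-1$, and $f-g=(x-z)e$. By (2.1), the full twist is
$$W[y]/(F(y))\to W[y]/(f)\oplus W[y]/(g)\to W[y]/(f,g),$$
with the quotient maps, up to sign.

In $W[y]/(f)$ we have $(y-z)g=F(y)=0$. So the ideal generated by $g$ there is $W\cdot(x-z)e$. Hence there is a subcomplex
$$Wf\xrightarrow{\,x-z\,}W\cdot(0,e)\to \big(W/(x-z)\big)e.$$
The quotient is $V_l\to V_l\oplus V_{l-1}\to V_{l-1}$, where $V_i$ is the free $W$-module of polynomials in $y$ of degree less than $i$. Its components $V_l\to V_l$ and $V_{l-1}\to V_{l-1}$ are isomorphisms. It is thus a contractible complex of free modules, so the inclusion is a homotopy equivalence. Attaching the merge and the split gives (b). ∎

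**Proposition 5.2.** *For an acyclic state, $H(v,w)$ is free over $R_G$ and lies in $t$-degrees congruent to $m+n$ modulo $2$. Its graded rank $h$ satisfies $h(\emptyset,\emptyset)=1$ and*
$$\begin{aligned}
h(v1,w1)&=(Q^{l-1}+A)\,h(v,w),\\
h(v0,w1)&=tQ^{l-1}h(v,1w),\\
h(v1,w0)&=tQ^{l-1}h(1v,w),\\
h(v0,w0)&=t^2Q^{l-1}\big(h(1v,1w)+h(0v,0w)\big).
\end{aligned}$$
*Here and in the proof, $l,m,n,N,G$ refer to the state on the left.*

*Proof.* A nonempty acyclic state has $l\ge1$, so one of the four cases applies. The vertex $N$ is isolated in the first case and an endpoint of a path in the next two. In the last case it is interior, with edges $m\to N\to n$.

Every state on the right has graph $G\setminus N$, except $(0v,0w)$. The graph of that state is $G$ with the vertex $N$ renumbered $1$ and the others shifted up. Its two edges at that vertex have types $\mathsf L,\mathsf R$ in place of $\mathsf R,\mathsf L$. So all these states are acyclic. We induct on $N$, and then on the number of pairs consisting of an $\mathsf R$-edge and a later $\mathsf L$-edge on the same path.

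*Case $(v1,w1)$.* The last strand has no crossings. Lemma 5.1(a) gives $H(v1,w1)\cong(Q^{l-1}+A)H(v,w)[x_N]$.

*Case $(v0,w1)$.* Draw the last $\mathsf R$-strand so that it moves to position $N$ at the very bottom, and apply the Markov move. The resulting strand starts at position $m$, passes in front of the other $l-1$ middle strands, and enters $B_l$. Absorb these $l-1$ crossings by (F1). This gives $H(v0,w1)\cong tQ^{l-1}H(v,1w)$. The isomorphism is linear over $\mathbb C[x_1,\dots,x_{N-1}]$, which surjects onto $R_G$.

*Case $(v1,w0)$.* This is symmetric to the previous case.

*Case $(v0,w0)$.* Pull the crossing of the last $\mathsf R$-strand with the last $\mathsf L$-strand to the far right. Remove it by the Markov move, which contributes $t$. We obtain a strand from bottom position $m$ to top position $n$. It can be placed in the middle layer, where it encircles $B_l$ as in Lemma 5.1(b).

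The first two terms of that lemma give $D(1v,1w)$. The third gives the diagram $D_0$ in which this strand runs to the left of $B_l$. Now $D_0$ is also obtained from $D(0v,0w)$ by the left Markov move at the crossing of its first $\mathsf R$- and $\mathsf L$-strands. So $H(D_0)\cong t^{-1}H(0v,0w)$, which is free over $R_G$ by induction.

By (F2), $x-z$ acts on $H(1v,1w)$ as $x_m-x_n$. The vertices $m,n$ lie on different paths of $G\setminus N$. By induction this map is injective, and its cokernel $M$ is free over $R_G$ of graded rank $h(1v,1w)$.

Both $tM$ and $t^2H(D_0)$ have $t$-parity $m+n-1$. The connecting map between them therefore vanishes, and we obtain an exact sequence
$$0\to t^2Q^{l-1}H(0v,0w)\to H(v0,w0)\to t^2Q^{l-1}M\to0 .$$
It is linear over $\mathbb C[x_1,\dots,x_{N-1}]$, hence over $R_G$. Freeness, parity and the recursion follow. ∎

Let $\operatorname{inv}$ count the pairs in a word consisting of a $1$ and a later $0$. Define $r(G)$ by
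$$h(v,w)=t^{m+n}Q^{\kappa}\prod_{i=0}^{l-1}(Q^i+A)\cdot r(G),\qquad \kappa=mn-m-n+\operatorname{inv}v+\operatorname{inv}w .$$
In passing to the five states on the right of Proposition 5.2, $\kappa$ drops by $0$, $l-1$, $l-1$, $2l-1$ and $2l$ respectively. Hence $r(\emptyset)=1$ and
$$r(G)=\begin{cases}(1+A\xi^l)\,r(G\setminus N)+T\xi^l\,r(G^\circ)&\text{if $N$ is interior to its path},\\ r(G\setminus N)&\text{otherwise},\end{cases}\tag{5.1}$$
where $G^\circ$ is the renumbered graph above.

**Corollary 5.3.** *Let $K$ come from an acyclic state $(v,w)$ with $l=1$. Let $v^{(k)},w^{(k)}$ be obtained by repeating each letter $k$ times. Then $H_k(K)$ is free over $\Lambda_k$, and $\overline P_k\doteq r(G(v^{(k)},w^{(k)}))$.*

*Proof.* The diagram $D(v^{(k)},w^{(k)})$ is the $k$-cable of $D(v,w)$ with one $B_k$ inserted. Using (F1) and (F3), slide its split vertex around the knot until it lies just below the merge vertex. These moves commute with the action of $\Lambda_k$ just above the merge. The result is the $k$-colored knot with one split followed by a merge. So, up to shift,
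$$H(v^{(k)},w^{(k)})\cong H_k(K)\otimes_{\Lambda_k}\mathbb C[x_1,\dots,x_k]$$
as $\Lambda_k$-modules.

On the left, $\Lambda_k$ acts by symmetric polynomials in the $k$ path variables. That side is therefore free over $\Lambda_k$, and so is its graded summand $H_k(K)$. Comparing graded dimensions gives $U_kP_k\doteq h(v^{(k)},w^{(k)})$. Finally, $U_k\doteq\prod_{i<k}(Q^i+A)$, and $P_k=\overline P_k$ by Theorem B. ∎

## 6. Solving the recursion

### Histories

Read (5.1) as a process on a queue whose head is the largest vertex. The head may always be deleted, with weight $1$. If it is interior to its path, there are two more options:

* delete and *mark* it, with weight $A\xi^l$;
* send it to the back of the queue, with weight $T\xi^l$.

Here $l$ is the current number of paths. Then $r(G)$ is the total weight of all runs. We encode runs by lattice paths, in the spirit of [GMV].

Let $G$ be a single path $y_1\to\dots\to y_N$, and put $s_i=N+1-y_i$. The vertex $y_i$ has its turns at times $s_i,s_i+N,\dots$, until it is deleted at some time $\tau_i$. It can survive a turn only if it has two neighbors at that time.

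Runs therefore correspond to *histories*. A history $\pi$ is a sequence of positive integers $\tau_1,\dots,\tau_N$ with
$$\tau_i\equiv s_i\pmod N,\qquad \tau_1=s_1,\qquad\tau_N=s_N,\qquad|\tau_{i+1}-\tau_i|<N,$$
together with a set of marked indices $1<i<N$, each satisfying $\tau_{i-1}>\tau_i<\tau_{i+1}$. Let $\Pi$ be the set of histories. For $T(p,p')$ one has $N=p+p'-1$ and $s_i=ip\bmod(p+p')$.

Let $\lambda_\pi(s)$ be the number of maximal intervals in $\{i:\tau_i\ge s\}$. This is the number of paths just before time $s$. The times at which a weight other than $1$ occurs form the set
$$E(\pi)=\{\tau_i-jN>0: 1\le i\le N,\ j\ge1\}\cup\{\tau_i: i\text{ marked}\}.$$
Define
$$\mathsf m_\pi=A^{\#\text{marks}}\;T^{\sum_i(\tau_i-s_i)/N}\;\xi^{\sum_{s\in E(\pi)}\lambda_\pi(s)},$$
$$c(\pi,\pi')=\sum_{s\in E(\pi')}\lambda_\pi(s+1)+\sum_{s\in E(\pi)}\lambda_{\pi'}(s).$$

Write $[\,\cdot\,]$ for the indicator of a condition. Put $u_i=[\tau_i<\tau_{i+1}]$, with $u_0=1$ and $u_N=0$, and put $\epsilon_i=[i\text{ is unmarked}]$. Each step $\tau_{i+1}-\tau_i$ has one positive and one negative possible value, and these differ by $N$. So a history is determined by its *code*
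$$\epsilon_N\,u_{N-1}\,\epsilon_{N-1}\,u_{N-2}\cdots\epsilon_2\,u_1 .$$
Order $\Pi$ lexicographically by codes. The matrix in Theorem C is
$$C_{\pi\pi'}=C_{\pi'\pi}=c(\pi,\pi')\qquad(\pi\le\pi').$$

The graph $G(v^{(k)},w^{(k)})$ consists of $k$ copies of $G$. The copies of each vertex are consecutive in the queue, always in the same order. Number the copies in that order. When one copy moves at time $s$, the earlier copies have completed time $s$ and the later ones have not. Corollary 5.3 therefore gives
$$\overline P_k\doteq\sum_{\pi_1,\dots,\pi_k\in\Pi}\ \prod_\alpha\mathsf m_{\pi_\alpha}\cdot\xi^{\sum_{\alpha<\gamma}c(\pi_\alpha,\pi_\gamma)}.\tag{6.1}$$

### The asymmetry of $c$ is local

At each *site* $(i,s)$ with $2\le i\le N$ we pose two *questions*.

1. Histories with $\tau_i=s$ and $u_i=1$ are asked for $\epsilon_i$.
2. Histories with $\tau_i=s$ and $\epsilon_i=1$ are asked for $u_{i-1}$.

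Whether a history is asked a question depends only on the preceding part of its code. Letters that are not asked for are forced: $u_i=0$ implies $\epsilon_i=1$, and $\epsilon_i=0$ implies $u_{i-1}=0$.

Let $I(\pi,\pi')$ be the number of questions that $\pi$ answers with $1$ and $\pi'$ answers with $0$. Let $\mu(\pi,\pi')$ be the number of sites marked in both. Put $b(\pi,\pi')=\sum_{s\in E(\pi')}\lambda_\pi(s)$.

**Lemma 6.1.** $c(\pi,\pi')=b(\pi,\pi')+b(\pi',\pi)+\mu(\pi,\pi')+I(\pi,\pi')$.

*Proof.* We must show that
$$J:=\sum_{s\in E(\pi')}\big(\lambda_\pi(s+1)-\lambda_\pi(s)\big)$$
equals $\mu+I$. Primes refer to $\pi'$. The summand is $u_i-u_{i-1}$ if $s=\tau_i$ for some $i$, and zero otherwise. With $g_i=[\tau_i<\tau_i']$, this gives
$$J=\sum_i(u_i-u_{i-1})\big(g_i+[\tau_i=\tau_i'](1-\epsilon_i')\big).$$

Since $g_1=g_N=0$, summation by parts gives
$$\sum_i(u_i-u_{i-1})g_i=\sum_{i\ge2}u_{i-1}(g_{i-1}-g_i).$$
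If $u_{i-1}=1$, then $\tau_i'-\tau_i=\tau'_{i-1}-\tau_{i-1}-N(1-u'_{i-1})$. These differences are multiples of $N$, so $g_{i-1}-g_i=[\tau_i=\tau_i'](1-u'_{i-1})$. Hence
$$J=\sum_{i\ge2:\ \tau_i=\tau_i'}\Big(u_{i-1}(1-u'_{i-1})+(1-\epsilon'_i)(u_i-u_{i-1})\Big).$$

If $\epsilon_i'=1$, the summand is $u_{i-1}(1-u'_{i-1})$. This is the contribution of the second question to $I$. If $\epsilon_i'=0$, then $u'_{i-1}=0$ and the summand is $u_i$. This is the contribution of the first question to $I$ when $\epsilon_i=1$, and the contribution to $\mu$ when $\epsilon_i=0$. ∎

The *tally* of a tuple $(\pi_1,\dots,\pi_k)$ lists the numbers $n_\nu^0,n_\nu^1$ of answers $0$ and $1$ to each question $\nu$.

Work down from $i=N$, where all $k$ histories are at $(N,s_N)$. At a site $(i,s)$, the histories with $u_{i-1}=1$ are those answering $1$ to the second question. The histories with $u_{i-1}=0$ are those answering $0$ to either question. So the tally determines how many histories use each site, each step and each mark. Moreover, the number of histories asked a given question is determined by the tallies for earlier letters of the code.

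**Lemma 6.2.** *On the tuples with a fixed tally, the following two statistics have the same distribution:*
$$\sum_{\alpha<\gamma}I(\pi_\alpha,\pi_\gamma),\qquad\sum_{\alpha<\gamma}\Big([\pi_\alpha>\pi_\gamma]+I\big(\min(\pi_\alpha,\pi_\gamma),\max(\pi_\alpha,\pi_\gamma)\big)\Big).$$

*Proof.* Fix a tally that occurs. Build the $k$ codes letter by letter. At each question $\nu$, choose which $n^1_\nu$ of the $n_\nu^0+n_\nu^1$ copies being asked answer $1$. Every sequence of choices gives $k$ histories. Indeed, the remaining conditions $\tau_i>0$ and $\tau_1=s_1$ depend only on which sites are used.

For each $\nu$, choose a linear order $\prec_\nu$ on the copies, which may depend on the letters already built. Count the triples $(\nu,\alpha,\gamma)$ such that $\alpha\prec_\nu\gamma$, copy $\alpha$ answers $1$, and copy $\gamma$ answers $0$. The choice at $\nu$ contributes a Gaussian binomial coefficient, whatever the earlier choices were. So this count has generating function
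$$\prod_\nu\begin{bmatrix}n_\nu^0+n_\nu^1\\ n_\nu^1\end{bmatrix}_\xi,$$
independently of the chosen orders.

Ordering the copies by index gives the first statistic. Now order them lexicographically by the letters already built, breaking ties by index. Take $\alpha<\gamma$ with $\pi_\alpha\ne\pi_\gamma$. At the first letter where their codes differ, both are asked the same question, and the contribution is $[\pi_\alpha>\pi_\gamma]$. At all later questions the smaller history comes first, so these contribute $I(\min,\max)$. This is the second statistic. ∎

### Proof of Theorem C

By Lemma 6.1, the summand of (6.1) is $\xi^{\sum_{\alpha<\gamma}I(\pi_\alpha,\pi_\gamma)}$ times a monomial whose $\xi$-exponent is
$$\sum_s\Big(\sum_\alpha\lambda_{\pi_\alpha}(s)\Big)\Big(\sum_\gamma[s\in E(\pi_\gamma)]\Big)+\sum_{\alpha<\gamma}\mu(\pi_\alpha,\pi_\gamma).$$
We have
$$\lambda_\pi(s)=\#\{i:\tau_i\ge s\}-\#\{i:\tau_i\ge s,\ \tau_{i+1}\ge s\}.$$
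So this exponent depends only on how many histories use each site, step and mark. The same is true of the exponents of $A$ and $T$. The monomial therefore depends only on the tally.

Apply Lemma 6.2 to each tally. Since $c-I$ is symmetric, we obtain
$$\overline P_k\doteq\sum_{\pi_1,\dots,\pi_k}\ \prod_\alpha\mathsf m_{\pi_\alpha}\cdot\xi^{\sum_{\alpha<\gamma}\left(C_{\pi_\alpha\pi_\gamma}+[\pi_\alpha>\pi_\gamma]\right)} .$$
Group the tuples by their multiplicities $\mathbf d$. By MacMahon's formula, the inversion generating function of the words with multiplicities $\mathbf d$ is the Gaussian multinomial coefficient. This proves (1.1). Freeness is Corollary 5.3, and the mirror statement is Lemma 4.1. ∎

**Example.** For the trefoil, $(s_i)=(2,4,1,3)$. In decreasing order, the histories are $(2,4,1,3)$, the same sequence with its third entry marked, and $(2,4,5,3)$. They give
$$(\mathsf m_\pi)=(1,\ A\xi,\ T\xi),\qquad C=\begin{pmatrix}0&1&1\\1&3&2\\1&2&2\end{pmatrix}.$$
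Up to the order of the nodes, this is the trefoil quiver of [KRSS].
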